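# Compressible Navier–Stokes system with spatially homogeneous random data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the isentropic Navier–Stokes system in $\mathbb R^3$, with $\gamma>3/2$, for random initial data with translation invariant law and finite mean energy per unit volume. We construct global homogeneous statistical solutions, extending the Vishik–Fursikov theorem to compressible fluids, and prove weak–strong uniqueness for them. In particular, global weak solutions exist for almost every realization of large data that need not be periodic or have a limit at infinity.

## 1 Introduction

The statistical theory of turbulence describes a fluid far from any wall by random fields whose law is invariant under translations. This description has been used for compressible fluids at least since Chandrasekhar [2]. A typical realization has infinite mass and energy and keeps oscillating at infinity. The first mathematical question is whether the equations of motion can be solved for such data.

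For incompressible fluids the answer is classical. Homogeneous statistical solutions were constructed by Vishik and Fursikov, see [16], and by Foias and Temam [10]. Dostoglou, Fursikov and Kahl [4] obtained isotropic solutions, and Basson [1] added the local energy inequality.

We know of no compressible counterpart. The weak solutions of Lions [12] and of Feireisl, Novotný and Petzeltová [9] require finite total energy, possibly measured on a period cell or relative to a far field state. The same holds for the recent results of Hong, Peng and Zhu [11] and of Liu and Zhang [13], which lower the adiabatic exponent. The statistical solutions of Fanelli and Feireisl [5] live on bounded domains.

This paper solves the problem in the whole range $\gamma>3/2$ of [9]. No smallness, smoothness or mixing is required of the data, and vacuum is allowed.

### 1.1 Field equations

The density $\varrho$, the velocity $\mathbf u$ and the momentum $\mathbf m=\varrho\mathbf u$ satisfy
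$$
\partial_t\varrho+\operatorname{div}\mathbf m=0,\qquad 
\partial_t\mathbf m+\operatorname{div}\mathbb M=\operatorname{div}\mathbb S(\nabla\mathbf u)
\tag{1.1}
$$
in $Q=[0,\infty)\times\mathbb R^3$, where
$$
\mathbb M=\varrho\mathbf u\otimes\mathbf u+p(\varrho)\mathbb I,\qquad p(\varrho)=\varrho^\gamma,\qquad 
\mathbb S(\nabla\mathbf u)=\mu\nabla\mathbf u+\lambda\operatorname{div}\mathbf u\,\mathbb I .
$$
Here $\mu>0$ and $\lambda\ge\mu/3$. The tensor $\mathbb S$ has the same divergence as the Newtonian stress with shear viscosity $\mu$ and bulk viscosity $\lambda-\mu/3$. We write $\nu=\mu+\lambda$.

The energy density is
$$
e=\frac{|\mathbf m|^2}{2\varrho}+P(\varrho),\qquad P(\varrho)=\frac{\varrho^\gamma}{\gamma-1}.
$$
It is extended to $\varrho=0$ as a convex lower semicontinuous function of $(\varrho,\mathbf m)$.

### 1.2 Energy per unit volume

In a homogeneous flow, the energy inequality controls only the expectation of $e$. A single realization therefore has locally finite energy only *after integration in time*. The compactness theory of [9, 12] starts from bounds that are uniform in time. Without them, the convective term and the pressure might concentrate on short time intervals.

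We replace the missing bounds by the local estimate
$$
\mathbf m\in L^2_tH^{-1+\sigma}_x\quad\text{for some }\sigma>0.
\tag{1.2}
$$
It follows from a bilinear inequality for the time integral of the positive tensor $\mathbb M$ (Lemma 5.2).

The linear part of that lemma is a potential estimate familiar from steady flows, see Plotnikov and Sokołowski [14]. The bilinear part is akin to Serre's compensated integrability [15], but tolerates a viscous stress that is merely square integrable. A bound of the form (1.2) also serves as the compactness criterion in [13], for solutions of finite total mass and energy.

### 1.3 Plan of the paper

- Section 2 defines homogeneous statistical solutions. The field equations hold pathwise, and the energy inequality holds in the mean.
- Section 3 derives a relative energy inequality per unit volume.
- Section 4 uses this inequality to prove weak–strong uniqueness.
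- Section 5 contains the main result, Theorem 5.1, on global existence.

## 2 Weak formulation

Let $\varrho_0\ge0$ and $\mathbf m_0$ be given, with $e_0=e(\varrho_0,\mathbf m_0)\in L^1_{\rm loc}(\mathbb R^3)$. Local integrability on $Q$ is always understood up to $t=0$.

**Definition 2.1 (Weak solution).** A pair $(\varrho,\mathbf u)$ with
$$
\varrho\ge0,\qquad e\in L^1_{\rm loc}(Q),\qquad \mathbf u,\nabla\mathbf u\in L^2_{\rm loc}(Q)
$$
is a *weak solution* with data $(\varrho_0,\mathbf m_0)$ if it satisfies the following two conditions.

- **Equation of continuity.** With $\varrho=\varrho_0$ and $\mathbf u=0$ for $t<0$,
$$
\partial_tb(\varrho)+\operatorname{div}(b(\varrho)\mathbf u)+\big(\varrho b'(\varrho)-b(\varrho)\big)\operatorname{div}\mathbf u=0\quad\text{in }\mathcal D'(\mathbb R^4)
\tag{2.1}
$$
for $b(z)=z$ and for every $b\in C^1[0,\infty)$ with compactly supported derivative.

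- **Momentum equation.** For every $\boldsymbol\varphi\in C^1_c(Q;\mathbb R^3)$,
$$
\iint_Q\Big[\mathbf m\cdot\partial_t\boldsymbol\varphi+(\mathbb M-\mathbb S):\nabla\boldsymbol\varphi\Big]=-\int\mathbf m_0\cdot\boldsymbol\varphi(0).
\tag{2.2}
$$

A *random field* is a Borel random variable with values in $L^1_{\rm loc}$. A tuple of random fields is *homogeneous* if its joint law is invariant under translations in $x$. For a homogeneous field $f$ we set
$$
\langle f\rangle=\mathbb E\int_Cf\,dx,\qquad C=(0,1)^3 .
$$
If $f$ and $\mathbf J$ are homogeneous and integrable in the mean, their expectations do not depend on $x$. Hence
$$
\mathbb E\int f\zeta\,dx=\langle f\rangle\int\zeta\,dx,\qquad \mathbb E\int\mathbf J\cdot\nabla\zeta\,dx=0\qquad\text{for }\zeta\in C^1_c(\mathbb R^3).
\tag{2.3}
$$
In particular, $\langle\operatorname{div}\mathbf J\rangle=0$ if $\operatorname{div}\mathbf J$ is also integrable in the mean.

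**Definition 2.2 (Homogeneous statistical solution).** A homogeneous tuple $(\varrho_0,\mathbf m_0,\varrho,\mathbf u)$ is a *homogeneous statistical solution* if $(\varrho,\mathbf u)$ is almost surely a weak solution with data $(\varrho_0,\mathbf m_0)$, and
$$
\langle e(\tau)\rangle+\int_0^\tau\langle\mathbb S(\nabla\mathbf u):\nabla\mathbf u\rangle\,dt\le\langle e_0\rangle<\infty\quad\text{for a.a. }\tau>0.
\tag{2.4}
$$

## 3 Relative energy per unit volume

Consider a homogeneous statistical solution and random functions $\tilde\varrho,\tilde{\mathbf u}\in C^1([0,T]\times\mathbb R^3)$ on the same probability space. We call $(\tilde\varrho,\tilde{\mathbf u})$ *admissible* if:

- it is jointly homogeneous with the solution;
- $\tilde\varrho$, $1/\tilde\varrho$, $\tilde{\mathbf u}$ and their first derivatives are bounded by a deterministic constant.

We use the relative energy of [6]. Written as a Bregman distance in the conservative variables, as in [8, Section 3], it differs from $e$ by an affine function of $(\varrho,\mathbf m)$:
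$$
\begin{aligned}
\mathcal E&=\tfrac12\varrho|\mathbf u-\tilde{\mathbf u}|^2+P(\varrho)-P'(\tilde\varrho)(\varrho-\tilde\varrho)-P(\tilde\varrho)\\
&=e-\tilde{\mathbf u}\cdot\mathbf m+\big(\tfrac12|\tilde{\mathbf u}|^2-P'(\tilde\varrho)\big)\varrho+p(\tilde\varrho).
\end{aligned}
$$

Fix $\zeta\in C_c^1(\mathbb R^3)$ with $\int\zeta=1$. Test the momentum equation with $\zeta\tilde{\mathbf u}$ and the equation of continuity with $\zeta(\frac12|\tilde{\mathbf u}|^2-P'(\tilde\varrho))$. The fluxes multiplying $\nabla\zeta$ are bounded by $c(1+e+|\nabla\mathbf u|)$, so their contributions have zero expectation by (2.3). With $D=\partial_t+\mathbf u\cdot\nabla$, we get for a.a. $\tau$
$$
\big[\langle\mathbf m\cdot\tilde{\mathbf u}\rangle\big]_0^\tau=\int_0^\tau\big\langle\mathbf m\cdot D\tilde{\mathbf u}+p(\varrho)\operatorname{div}\tilde{\mathbf u}-\mathbb S(\nabla\mathbf u):\nabla\tilde{\mathbf u}\big\rangle\,dt,
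$$
$$
\Big[\big\langle\varrho\big(\tfrac12|\tilde{\mathbf u}|^2-P'(\tilde\varrho)\big)\big\rangle\Big]_0^\tau=\int_0^\tau\big\langle\varrho\tilde{\mathbf u}\cdot D\tilde{\mathbf u}-\varrho DP'(\tilde\varrho)\big\rangle\,dt .
$$
Combining these identities with (2.4) proves the next statement.

**Proposition 3.1 (Mean relative energy inequality).** *For every admissible pair and a.a. $\tau\in(0,T)$,*
$$
\begin{aligned}
&\big[\langle\mathcal E\rangle\big]_0^\tau+\int_0^\tau\langle\mathbb S(\nabla\mathbf u):\nabla(\mathbf u-\tilde{\mathbf u})\rangle\,dt\\
&\qquad\le\int_0^\tau\big\langle\varrho(\tilde{\mathbf u}-\mathbf u)\cdot D\tilde{\mathbf u}-p(\varrho)\operatorname{div}\tilde{\mathbf u}-\varrho DP'(\tilde\varrho)+\partial_tp(\tilde\varrho)\big\rangle\,dt .
\end{aligned}
\tag{3.1}
$$

## 4 Weak–strong uniqueness

Let the admissible pair be a classical solution of (1.1), with $\nabla^2\tilde{\mathbf u}$ also bounded by a deterministic constant. Write $\mathbf w=\tilde{\mathbf u}-\mathbf u$ and $\tilde{\mathbb S}=\mathbb S(\nabla\tilde{\mathbf u})$. Fix constants such that $0<\varrho_-\le\tilde\varrho\le\varrho_+$.

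### 4.1 Convection and pressure

The classical solution satisfies
$$
\begin{aligned}
D\tilde{\mathbf u}&=-\nabla P'(\tilde\varrho)+\tilde\varrho^{-1}\operatorname{div}\tilde{\mathbb S}-\mathbf w\cdot\nabla\tilde{\mathbf u},\\
DP'(\tilde\varrho)&=-p'(\tilde\varrho)\operatorname{div}\tilde{\mathbf u}-\mathbf w\cdot\nabla P'(\tilde\varrho),\\
\langle\partial_tp(\tilde\varrho)\rangle&=\big\langle\big(p(\tilde\varrho)-\tilde\varrho p'(\tilde\varrho)\big)\operatorname{div}\tilde{\mathbf u}\big\rangle .
\end{aligned}
$$
Since $0\le p(\varrho)-p'(\tilde\varrho)(\varrho-\tilde\varrho)-p(\tilde\varrho)\le(\gamma-1)\mathcal E$, inequality (3.1) becomes
$$
\big[\langle\mathcal E\rangle\big]_0^\tau+\mu\int_0^\tau\langle|\nabla\mathbf w|^2\rangle\,dt\le\int_0^\tau\big(c\langle\mathcal E\rangle+\mathcal I\big)\,dt,
\tag{4.1}
$$
where
$$
\mathcal I=\Big\langle\frac{\varrho}{\tilde\varrho}\,\mathbf w\cdot\operatorname{div}\tilde{\mathbb S}+\tilde{\mathbb S}:\nabla\mathbf w\Big\rangle .
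$$

### 4.2 Viscous remainder

On a bounded domain, $\mathcal I$ is estimated by Poincaré's inequality. Here the weak solution may have arbitrarily large vacuum regions, so we use that inequality only where the relative energy is locally small.

Let $G=\mathcal E*\exp(-|\cdot|)$, with convolution in $x$. Then $\langle G\rangle=c\langle\mathcal E\rangle$ and $|\nabla G|\le G$. For a small constant $\delta>0$, put
$$
O=\{G<2\delta\},\qquad \chi=\min\{1,(2-G/\delta)_+\}.
$$
Both $\chi$ and $\nabla\chi$ vanish a.e. outside $O$, and
$$
1-\chi+|\nabla\chi|^2\le cG.
\tag{4.2}
$$

If the unit cube $C$ meets $O$, then $\int_C\mathcal E\le12\delta$. For small $\delta$, this forces $\varrho\ge\varrho_-/2$ on at least half of $C$. Poincaré's inequality on $C$ then gives $\int_C|\mathbf w|^2\le c\int_C(|\nabla\mathbf w|^2+\mathcal E)$. Taking expectations,
$$
\langle 1_O|\mathbf w|^2\rangle\le c\langle|\nabla\mathbf w|^2+\mathcal E\rangle .
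\tag{4.3}
$$
We may therefore apply (2.3) to $\mathbf J=\chi\tilde{\mathbb S}^t\mathbf w$, which yields
$$
\mathcal I=\Big\langle\Big(\frac{\varrho}{\tilde\varrho}-\chi\Big)\mathbf w\cdot\operatorname{div}\tilde{\mathbb S}+(1-\chi)\tilde{\mathbb S}:\nabla\mathbf w-\mathbf w\cdot\tilde{\mathbb S}\nabla\chi\Big\rangle .
$$

Where $\varrho\ge2\varrho_+$, the first term is at most $c(\varrho+\varrho|\mathbf w|^2)\le c\mathcal E$. Elsewhere $|\varrho-\tilde\varrho|^2\le c\mathcal E$, and the first term is at most
$$
c(1-\chi)\varrho|\mathbf w|+c\chi|\varrho-\tilde\varrho||\mathbf w|\le\varepsilon1_O|\mathbf w|^2+c_\varepsilon(\mathcal E+G).
$$
By (4.2), the other two terms are at most $\varepsilon(|\nabla\mathbf w|^2+1_O|\mathbf w|^2)+c_\varepsilon G$. Choosing $\varepsilon$ small and using (4.3), we find
$$
\mathcal I\le\tfrac\mu2\langle|\nabla\mathbf w|^2\rangle+c\langle\mathcal E\rangle .
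$$

### 4.3 Conclusion

Gronwall's lemma now applies to (4.1).

**Theorem 4.1 (Weak–strong uniqueness).** *Let $\gamma>1$. Consider a homogeneous statistical solution and an admissible classical solution $(\tilde\varrho,\tilde{\mathbf u})$ of (1.1) on $[0,T]$, with $\nabla^2\tilde{\mathbf u}$ bounded by a deterministic constant. Then*
$$
\langle\mathcal E(\tau)\rangle\le\exp(c\tau)\langle\mathcal E(0)\rangle\quad\text{for a.a. }\tau\in(0,T).
$$
*If the initial data coincide, then almost surely $\varrho=\tilde\varrho$ and $\mathbf u=\tilde{\mathbf u}$ a.e. in $(0,T)\times\mathbb R^3$.*

## 5 Existence theory

**Theorem 5.1 (Global existence).** *Let $\gamma>3/2$. Let $\mathcal V_0$ be a translation invariant Borel probability measure on $L^1_{\rm loc}(\mathbb R^3;\mathbb R\times\mathbb R^3)$ under which*
$$
\varrho_0\ge0\ \text{ and }\ \varrho_0\not\equiv0\quad\text{almost surely},\qquad\langle e_0\rangle<\infty .
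$$
*Then there is a homogeneous statistical solution whose initial data have law $\mathcal V_0$. If $\mathcal V_0$ is rotation invariant, the solution can be chosen with rotation invariant law.*

*In particular, a global weak solution exists for $\mathcal V_0$-almost every $(\varrho_0,\mathbf m_0)$.*

For example, $(\log\varrho_0,\mathbf u_0)$ may be any homogeneous Gaussian random field. The theorem also covers quasi-periodic data $(\varrho_0,\mathbf m_0)(x)=\mathbf F(\theta+\mathsf Mx)$ for almost every phase $\theta$. Here $\mathbf F$ is a continuous function on a torus of any dimension, with positive first component, and $\mathsf M$ is any frequency matrix.

### 5.1 Approximation scheme

We use the following existence theorem of Lions–Feireisl type [9, 12]; see [11, Section 1.1] for the periodic statement in this form. *If $\gamma>3/2$, every periodic datum with $e_0\in L^1_{\rm loc}$ has a periodic weak solution in the sense of Definition 2.1. This solution satisfies (2.4) with $\langle\cdot\rangle$ replaced by the average over a period cell.* For $\varrho_0\equiv0$ we take the zero solution.

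We periodize the initial law as in the incompressible theory [16]. Restrict a sample of $\mathcal V_0$ to $C_n=[-n/2,n/2)^3$, extend it periodically, and translate it by an independent vector $y$ uniformly distributed in $C_n$. The result is homogeneous and has mean energy $\langle e_0\rangle$. Conditionally on $y+B_R\subset C_n$, its restriction to $B_R$ has the original law. These laws therefore converge weakly to $\mathcal V_0$.

By the law of large numbers, we may replace the law of the restriction to $C_n$ by an empirical measure with finitely many atoms. This can be done so that the mean energy and, in the Prokhorov metric, the periodized law each change by less than $1/n$. For each atom we choose one periodic weak solution and translate it by $y$.

We obtain homogeneous statistical solutions $(\varrho_{0,n},\mathbf m_{0,n},\varrho_n,\mathbf u_n)$ whose initial laws converge to $\mathcal V_0$, and
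$$
\langle e_n(\tau)\rangle+\int_0^\tau\langle\mathbb S(\nabla\mathbf u_n):\nabla\mathbf u_n\rangle\,dt\le\langle e_0\rangle+\frac1n .
\tag{5.1}
$$
For a weak solution, define
$$
\mathcal N(T,R)=\int_{B_R}e_0+\int_0^T\!\!\int_{B_R}\big(e+|\nabla\mathbf u|^2\big).
$$
The approximations satisfy
$$
\mathbb E\,\mathcal N_n(T,R)\le c(1+T)R^3.
\tag{5.2}
$$

### 5.2 A priori bounds

This subsection is deterministic. Fix $T,R\ge1$ and a weak solution with $\mathcal N(T+1,5R)\le N$. Constants implied by $\lesssim$ depend only on $T,R,N,\gamma,\mu,\lambda$ and on fixed cut-off functions. Set
$$
\kappa=\frac{2\gamma-3}{2\gamma+2}\in(0,1).
$$
We write $f_r=f*\eta_r$ for mollification in $x$. Here $\eta_r=r^{-3}\eta(\cdot/r)$, and $\eta\in C_c^\infty(B_1)$ is radial and non-negative with integral one.

Since $|\mathbf m|\le c(1+e)$, the equation of continuity gives
$$
\operatorname*{ess\,sup}_{t\in(0,T)}\int_{B_{4R}}\varrho\lesssim1 .
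\tag{5.3}
$$

#### 5.2.1 A bilinear inequality for positive tensors

**Lemma 5.2.** *Let $\mathbb A\in L^1$, $\mathbb F\in L^2$ and $\mathbf g\in L^1$ vanish outside a ball $B\subset\mathbb R^3$. Suppose that $\mathbb A$ is symmetric, that $\mathbb A\ge\pi\mathbb I$ for a function $\pi\ge0$, and that*
$$
\operatorname{div}\mathbb A=\operatorname{div}\mathbb F+\mathbf g\quad\text{in }\mathcal D'(\mathbb R^3).
\tag{5.4}
$$
*Then $a=\operatorname{tr}\mathbb A$ satisfies, for $0<r\le2$,*
$$
\sup_x\int_{B(x,r)}a\le cr,\qquad
\iint_{|x-y|<r}\pi(x)a(y)\,dx\,dy\le cr^2\log\frac4r .
\tag{5.5}
$$
*The constant depends only on $B$ and on bounds for the three norms.*

*Proof.* Let $\Phi(z)=(r^2+|z|^2)^{1/2}$ and $\mathbb H=\nabla^2\Phi$. Then $|\nabla^k\Phi|\le c\Phi^{1-k}$ for $k=1,2,3$. The eigenvalues of $\mathbb H$ are $\Phi^{-1},\Phi^{-1},r^2\Phi^{-3}$. Thus $\mathbb H\ge0$ everywhere, and $\mathbb H\ge\mathbb I/(3r)$ for $|z|\le r$.

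*Step 1.* Testing (5.4) with $\nabla\Phi(\cdot-x)$ gives
$$
\frac1{3r}\int_{B(x,r)}a\le c\|\mathbb F\|_2\,\big\||\cdot-x|^{-1}\big\|_{L^2(B)}+\|\mathbf g\|_1\le c .
$$
This is the first bound in (5.5). Summing over dyadic shells, we get
$$
\|\Phi^{-1}*a\|_\infty\le c\log(4/r).
\tag{5.6}
$$
In three dimensions, $(\Phi^{-2}*\Phi^{-2})(z)\le c\min\{|z|^{-1},r^{-1}\}\le c\Phi(z)^{-1}$. Hence
$$
\|\Phi^{-2}*a\|_2^2\le c\int a\,(\Phi^{-1}*a)\le c\log(4/r).
\tag{5.7}
$$

*Step 2.* With subscripts on $\Phi$ denoting derivatives, and with summation over repeated indices, define
$$
\mathcal B(x,y)=A_{ij}(x)A_{kl}(y)\,\big(\Phi_{ij}\Phi_{kl}-\Phi_{ik}\Phi_{jl}\big)(x-y).
$$
This expression is bilinear in the two matrices. On the pair $\mathbf v\otimes\mathbf v$, $\mathbf w\otimes\mathbf w$ it equals
$$
(\mathbf v\cdot\mathbb H\mathbf v)(\mathbf w\cdot\mathbb H\mathbf w)-(\mathbf v\cdot\mathbb H\mathbf w)^2\ge0 .
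$$
It is therefore non-negative on all pairs of positive semidefinite matrices. Replacing $\mathbb A(x)$ by $\pi(x)\mathbb I$ yields
$$
\mathcal B(x,y)\ge\pi(x)\,\mathbb A(y):\big((\operatorname{tr}\mathbb H)\mathbb H-\mathbb H^2\big)\ge\frac{2}{9r^2}\,\pi(x)a(y)1_{|x-y|<r}.
\tag{5.8}
$$

*Step 3.* The kernel has divergence form:
$$
\Phi_{ij}\Phi_{kl}-\Phi_{ik}\Phi_{jl}=\partial_j(\Phi_i\Phi_{kl})-\partial_k(\Phi_i\Phi_{jl}).
$$
Apply (5.4) in the variable $x$ to the first term. Apply it in the variable $y$ to the second, using the symmetry of $\mathbb A$. Since $|\mathbb A|\le a$, estimates (5.6) and (5.7) give
$$
\iint\mathcal B\le c\int|\mathbf g|\,(\Phi^{-1}*a)+c\int|\mathbb F|\,(\Phi^{-2}*a)\le c\log(4/r).
$$
Together with (5.8), this proves the second bound. $\square$

#### 5.2.2 Momentum

Choose $\chi\in C_c^\infty([0,T+1)\times B_{5R})$ with $0\le\chi\le1$ and $\chi=1$ on $[0,T]\times B_{4R}$. Set
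$$
\mathbb A=\int_0^\infty\chi\mathbb M\,dt,\qquad\pi=\int_0^\infty\chi p(\varrho)\,dt,\qquad\mathbb F=\int_0^\infty\chi\mathbb S\,dt .
$$
By (2.2), equation (5.4) holds with
$$
\mathbf g=\chi(0)\mathbf m_0+\int_0^\infty\big(\mathbf m\,\partial_t\chi+(\mathbb M-\mathbb S)\nabla\chi\big)\,dt.
$$
Moreover, $\|\mathbb A\|_1+\|\mathbb F\|_2+\|\mathbf g\|_1\lesssim1$, so Lemma 5.2 applies.

For $x\in B_{3R}$ and $0<r\le1$, define
$$
\Theta_r(x)=\int_{B(x,r)}\Big(\frac{|\mathbf m_0|}{r^3}+\frac{a+s}{r^4}\Big)\,dy,\qquad s=1_{B_{4R}}\int_0^T|\mathbb S|\,dt .
$$
The momentum equation shows that, for a.a. $t\in(0,T)$,
$$
\Big|\int\mathbf m(t)\phi\Big|\lesssim\Theta_r(x)\quad\text{whenever }\phi\in C_c^1(B(x,r)),\ |\nabla\phi|\lesssim r^{-4}.
\tag{5.9}
$$

We claim that
$$
\Theta_r\lesssim r^{-3},\qquad\int_{B_{3R}}\pi_r\Theta_r\lesssim r^{-2}\log(4/r).
\tag{5.10}
$$
The first bound follows from (5.5) and $\|s\|_2\lesssim1$. For the second, note that $\|\pi_r\|_\infty\lesssim r^{-2}$ by (5.5), and hence $\|\pi_r\|_2\lesssim r^{-1}$. The contributions of $\mathbf m_0$, $s$ and $a$ are then bounded, up to constants, by
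$$
\|\pi_r\|_\infty,\qquad r^{-1}\|\pi_r\|_2\|s\|_2,\qquad r^{-4}\iint_{|x-y|<2r}\pi(x)a(y),
$$
respectively. The claim follows from (5.5).

Now consider the set where the averaged density is large:
$$
\mathcal H_r=\big\{(t,x)\in(0,T)\times B_{3R}:\ \varrho_r(t,x)>r^{\kappa-2}\big\}.
$$
Jensen's inequality gives $\int_0^T(\varrho_r)^\gamma\,dt\le\pi_r$ on $B_{3R}$. Thus the time section of $\mathcal H_r$ at $x$ has length at most $r^{\gamma(2-\kappa)}\pi_r(x)$. Since $\Theta_r$ does not depend on time,
$$
\iint_{\mathcal H_r}\Theta_r\lesssim r^{2\gamma-2-\gamma\kappa}\log(4/r)\lesssim r^{1+\kappa}.
\tag{5.11}
$$
The last step uses $(\gamma+1)\kappa<2\gamma-3$.

**Proposition 5.3.** *For every $\zeta\in C_c^\infty(B_{2R})$,*
$$
\|\zeta\mathbf m\|_{L^2(0,T;H^{-1+\kappa/4}(\mathbb R^3))}\lesssim1 .
$$

*Proof.* The function $(\zeta\mathbf m)_r$ is supported in $B_{3R}$. On $\mathcal H_r$, estimates (5.9) and (5.10) give $|(\zeta\mathbf m)_r|^2\lesssim r^{-3}\Theta_r$. Off $\mathcal H_r$, the Cauchy–Schwarz inequality gives
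$$
|(\zeta\mathbf m)_r|^2\lesssim\varrho_r\,(\varrho|\mathbf u|^2)_r\le r^{\kappa-2}(\varrho|\mathbf u|^2)_r .
$$
By (5.11), it follows that $\int_0^T\|(\zeta\mathbf m)_r\|_2^2\,dt\lesssim r^{\kappa-2}$.

By Plancherel's theorem, $\|f\|^2_{H^{-\sigma}}\le c\int_0^1r^{2\sigma-1}\|f_r\|_2^2\,dr$ for $\sigma>0$. Taking $\sigma=1-\kappa/4$ completes the proof. $\square$

#### 5.2.3 Velocity

The dissipation controls only $\nabla\mathbf u$. To control $\mathbf u$ itself, we show that a fixed amount of mass remains spread out at all times.

**Proposition 5.4.** *If $\int_{B_{2R}}\varrho(t)\ge1$ for a.a. $t\in(0,T)$, then $\|\mathbf u\|_{L^2((0,T)\times B_{2R})}\lesssim1$.*

*Proof.* By (5.9), $|\partial_t\varrho_r|=|\operatorname{div}\mathbf m_r|\lesssim\Theta_r/r$. Hence, by (5.11), uniformly in $t$,
$$
\int_{B_{3R}}\big(\varrho_r(t)-r^{\kappa-2}\big)_+\lesssim r^{(2-\kappa)(\gamma-1)}\int_{B_{4R}}\varrho_0^\gamma+\frac1r\iint_{\mathcal H_r}\Theta_r\lesssim r^{\kappa/2}.
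$$
Fix $t$ and let $V_r=\{x\in B_{3R}:\varrho_r>2r^{\kappa-2}\}$. Then $\int_{V_r}\varrho_r\lesssim r^{\kappa/2}$. Define
$$
\omega=\sum_{r=2^{-j}\le r_0}1_{V_r}*\eta_r,\qquad\varrho^*=1_{B_{2R}}(1-\omega)_+\varrho .
$$
We have $\int\varrho\,\omega\lesssim r_0^{\kappa/2}$. We can thus fix $r_0$, depending only on the permitted constants, so that $\int\varrho^*\ge1/2$.

For dyadic $r\le r_0$, we have $(1-\omega)_+\le1_{B_{3R}\setminus V_r}*\eta_r$ on $B_{2R}$. Consequently,
$$
\int_{B(x,r)}\varrho^*\le\int_{B(x,2r)\cap(B_{3R}\setminus V_r)}\varrho_r\lesssim r^{1+\kappa}.
$$
Together with (5.3), this gives $\iint\varrho^*(x)\varrho^*(y)|x-y|^{-1}\lesssim1$. In other words, $\|\varrho^*\|_{\dot H^{-1}}\lesssim1$.

Let $\bar{\mathbf u}$ be the average of $\mathbf u$ over $B_{2R}$. Pair $\varrho^*$ with an $H^1$ extension of $|\mathbf u-\bar{\mathbf u}|$ and use (5.3). This gives
$$
\tfrac12|\bar{\mathbf u}|\le\int\varrho^*|\mathbf u|+\int\varrho^*|\mathbf u-\bar{\mathbf u}|\lesssim\|\sqrt\varrho\,\mathbf u\|_{L^2(B_{2R})}+\|\nabla\mathbf u\|_{L^2(B_{2R})}.
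$$
The right-hand side is bounded in $L^2(0,T)$, and Poincaré's inequality finishes the proof. $\square$

#### 5.2.4 Effective viscous flux and pressure

We need Lions' identity [12] without any energy bound that is uniform in time. Set
$$
\alpha=\frac\kappa{24},\qquad\frac1q=\frac12+\alpha,\qquad\text{so that}\quad W^{1,q}(\mathbb R^3)\subset H^{1-\kappa/8}(\mathbb R^3).
$$
We denote Sobolev duality by $(\cdot,\cdot)$. We will use the fact that
$$
(f,v)=\int fv\quad\text{if }f\in L^1\cap H^{-1},\ v\in H^1,\ fv\in L^1.
\tag{5.12}
$$
This follows by mollification when $v$ is bounded, and then by truncation. Finally, let
$$
\mathbb S_0=\mu(\nabla\mathbf u-\nabla^t\mathbf u)+\nu\operatorname{div}\mathbf u\,\mathbb I.
$$
This tensor has the same divergence as $\mathbb S$.

**Lemma 5.5.** *Suppose that, on $(0,T)\times B_{2R}$,*
$$
0\le\varrho\in L^\infty_tL^1_x,\qquad\mathbf u\in L^2_tH^1_x,\qquad\varrho|\mathbf u|^2,\ \bar p\in L^1,\qquad\mathbf m=\varrho\mathbf u\in L^2_tH^{-1+\kappa/4}_{x,\rm loc},
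$$
*and that (2.2) holds with $\bar p$ in place of $p(\varrho)$. Let $\beta\in L^\infty$ and $h\in L^2$ vanish for $x$ outside a compact subset of $B_{2R}$, and let $\partial_t\beta+\operatorname{div}(\beta\mathbf u)=h$. Put*
$$
\mathbf W=\nabla\Delta^{-1}\beta,\qquad\mathbf Z=\partial_t\mathbf W+\mathbf u\cdot\nabla\mathbf W .
$$
*Then $\mathbf W$ is Hölder continuous on $[0,T]\times\overline B_{2R}$, with norm controlled by $\|\beta\|_\infty$, $\|h\|_2$ and $\|\mathbf u\|_2$. Moreover,*
$$
\|\mathbf Z\|_{L^2_tW^{1,q}_x}\le c\big(\|h\|_{L^2_tL^q_x}+\|\mathbf u\|_{L^2_tH^1_x}\|\beta\|_{L^\infty_tL^{1/\alpha}_x}\big).
\tag{5.13}
$$
*For every $\varphi\in C_c^\infty([0,T)\times B_{2R})$,*
$$
\begin{aligned}
\iint\varphi\,(\bar p-\nu\operatorname{div}\mathbf u)\beta={}&-\int_0^T(\varphi\mathbf m,\mathbf Z)\,dt-\int\varphi(0)\,\mathbf m_0\cdot\mathbf W(0)\\
&-\iint\mathbf W\cdot\Big[\mathbf m\,\partial_t\varphi+(\varrho\mathbf u\otimes\mathbf u+\bar p\,\mathbb I-\mathbb S_0)\nabla\varphi\Big].
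\end{aligned}
\tag{5.14}
$$

*Proof.* Extend $\mathbf u$ from $B_{2R}$ to $H^1(\mathbb R^3)$. Elliptic estimates bound $\mathbf W$ in $L^\infty_tC^{1/2}_x$. They also bound
$$
\partial_t\mathbf W=\nabla\Delta^{-1}h-\nabla\Delta^{-1}\operatorname{div}(\beta\mathbf u)
$$
in $L^2_tL^2_{x,\rm loc}$. Interpolation gives the Hölder continuity.

With $\mathcal R_{ij}=\partial_i\partial_j\Delta^{-1}$, we have
$$
Z_i=\partial_i\Delta^{-1}h+u_j\mathcal R_{ij}\beta-\mathcal R_{ij}(u_j\beta).
$$
Estimate (5.13) follows from the Calderón–Zygmund theorem and the Calderón–Coifman–Meyer commutator inequality [3]:
$$
\big\|\nabla\big(v\,\mathcal R_{ij}\beta-\mathcal R_{ij}(v\beta)\big)\big\|_q\le c\|\nabla v\|_2\|\beta\|_{1/\alpha}.
$$

To prove (5.14), test the momentum equation with $\varphi\mathbf W_\delta$. Its spatial gradient is bounded and its time derivative lies in $L^2_tL^\infty_x$. Since $\mathbf m\in L^2_tL^1_x$, this test is justified by mollification in time.

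Replace $\mathbb S$ by $\mathbb S_0$. The matrix $\nabla\mathbf W_\delta$ is symmetric with trace $\beta_\delta$, so $\mathbb S_0:\nabla\mathbf W_\delta=\nu\beta_\delta\operatorname{div}\mathbf u$. Using (5.12), we obtain (5.14) with $\beta,\mathbf W,\mathbf Z$ replaced by $\beta_\delta,\mathbf W_\delta,\mathbf Z_\delta+\mathbf c^\delta$, where
$$
\mathbf c^\delta(x)=\int\eta_\delta(x-y)\,\big(\mathbf u(x)-\mathbf u(y)\big)\cdot\nabla\mathbf W(y)\,dy .
$$
The inequality $\|\mathbf u-\mathbf u(\cdot-z)\|_2\le|z|\|\nabla\mathbf u\|_2$ gives
$$
\delta^{-1}\|\mathbf c^\delta\|_q+\|\nabla\mathbf c^\delta\|_q\le c\|\nabla\mathbf u\|_2\|\nabla\mathbf W\|_{1/\alpha}.
$$
Thus $\mathbf c^\delta\rightharpoonup0$ in $L^2_tW^{1,q}_x$, and the duality term converges as $\delta\to0$. The remaining terms converge by dominated convergence. $\square$

Fix a smooth, concave, non-decreasing function $T_1$ with $T_1(z)=z$ for $z\le1$ and $T_1(z)=2$ for $z\ge3$. Put $T_k(z)=kT_1(z/k)$ for $k\in\mathbb N$.

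**Corollary 5.6.** *If also $\|\mathbf u\|_{L^2((0,T)\times B_{2R})}\le N$, then $\int_0^{T/2}\int_{B_R}\varrho^{\gamma+\alpha}\lesssim1$.*

*Proof.* Let $b_k=(1+T_k)^\alpha$, so that $0\le zb_k'(z)\le b_k(z)\le(1+z)^\alpha$. Take a non-negative $\zeta\in C_c^\infty(B_{2R})$ equal to one on $B_R$. By (2.1) and Proposition 5.3, Lemma 5.5 applies with
$$
\beta=\zeta b_k(\varrho),\qquad h=\zeta\big(b_k(\varrho)-\varrho b_k'(\varrho)\big)\operatorname{div}\mathbf u+b_k(\varrho)\,\mathbf u\cdot\nabla\zeta .
$$
By (5.3), $\beta$ is bounded in $L^\infty_tL^{1/\alpha}_x$ and $h$ is bounded in $L^2_tL^q_x$, uniformly in $k$. Since $1/\alpha>3$, the field $\mathbf W$ is uniformly bounded.

Take $\varphi\ge0$ equal to one on $[0,T/2]\times B_R$. Then (5.13), (5.14) and Proposition 5.3 give $\iint\varphi\zeta\varrho^\gamma b_k(\varrho)\lesssim1$. Let $k\to\infty$. $\square$

### 5.3 Limit of infinite period

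#### 5.3.1 Almost sure convergence

We first show that the norms $\|\mathbf u_n\|_{L^2((0,T)\times B_j)}$ are bounded in probability for every $T$ and $j$. The equation of continuity gives, for a.a. $t<T$,
$$
\int_{B_{2R}}\varrho_n(t)\ge\int_{B_R}\varrho_{0,n}-\frac2R\int_0^T\!\!\int_{B_{2R}}|\mathbf m_n| .
$$
The last term has expectation at most $cTR^2$. It therefore exceeds $R^{5/2}$ with probability at most $cTR^{-1/2}$.

By the ergodic theorem, $|B_R|^{-1}\int_{B_R}\varrho_0$ converges $\mathcal V_0$-almost surely to the conditional mean of the density given the invariant $\sigma$-field. This limit is almost surely positive, because $\varrho_0\equiv0$ almost surely on the invariant event where it vanishes. Hence
$$
\mathcal V_0\Big(\int_{B_R}\varrho_0>R^{5/2}+1\Big)\to1\quad\text{as }R\to\infty .
$$
This event is open in $L^1_{\rm loc}$. By the portmanteau theorem, the hypothesis of Proposition 5.4 holds with probability arbitrarily close to one, for $R$ large and then all large $n$. That proposition and (5.2) prove the assertion.

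Set $N_{n,j}=\mathcal N_n(j,j)+\|\mathbf u_n\|_{L^2((0,j)\times B_j)}$. Using the extension to $t<0$ from Definition 2.1, consider
$$
Y_n=\big(\varrho_{0,n},\mathbf m_{0,n};\ \varrho_n,\mathbf u_n,\varrho_n\log\varrho_n;\ (N_{n,j})_{j\in\mathbb N}\big)
$$
in the Polish space $L^1_{\rm loc}(\mathbb R^3)^4\times H^{-3}_{\rm loc}(\mathbb R^4)^5\times\mathbb R^{\mathbb N}$. Bounded subsets of $L^1_{\rm loc}(\mathbb R^4)$ are precompact in $H^{-3}_{\rm loc}$, so the laws of $Y_n$ are tight.

By the theorems of Prokhorov and Skorokhod, we may pass to a subsequence and change the probability space so that $Y_n$ converges almost surely. The law of $Y_n$ is carried by the translates of finitely many periodic solutions, which form a compact set. The new variables therefore still consist of such solutions.

Almost surely, $\sup_nN_{n,j}<\infty$ for all $j$, the initial data converge in $L^1_{\rm loc}$, and
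$$
\varrho_n\rightharpoonup\varrho\ \text{ in }L^\gamma_{\rm loc},\qquad(\mathbf u_n,\nabla\mathbf u_n)\rightharpoonup(\mathbf u,\nabla\mathbf u)\ \text{ in }L^2_{\rm loc},
$$
$$
\varrho_n\log\varrho_n\rightharpoonup\varrho\log\varrho+d\ \text{ in }L^1_{\rm loc}.
$$
By convexity, $d\ge0$. By the strong convergence of the data, $d=0$ for $t<0$.

The limits are random fields, since $L^1_{\rm loc}$ inherits its Borel sets from $H^{-3}_{\rm loc}$ by the Lusin–Souslin theorem. Translations act continuously, so $(\varrho_0,\mathbf m_0,\varrho,\mathbf u,d)$ is homogeneous. Its initial law is $\mathcal V_0$.

In the next two subsections we fix an outcome with these properties. A bar denotes a weak limit along a further subsequence. This subsequence may depend on the outcome, but $\varrho$, $\mathbf u$ and $d$ do not depend on its choice.

#### 5.3.2 Momentum equation

For bounded $b$ as in (2.1), the Aubin–Lions lemma shows that $b(\varrho_n)$ is precompact in $L^2_tH^{-1}_{x,\rm loc}$. Thus
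$$
\overline{b(\varrho)\mathbf u}=\overline{b(\varrho)}\,\mathbf u .
\tag{5.15}
$$
On each compact set $K$,
$$
\|(\varrho_n-T_k(\varrho_n))\mathbf u_n\|_{L^1(K)}\le\|\varrho_n|\mathbf u_n|^2\|_{L^1(K)}^{1/2}\,\|\varrho_n1_{\varrho_n>k}\|^{1/2}_{L^1(K)}\le ck^{(1-\gamma)/2}.
$$
Since $\overline{T_k(\varrho)}\to\varrho$ in $L^1_{\rm loc}$, it follows that $\mathbf m_n\rightharpoonup\mathbf m=\varrho\mathbf u$. In particular, (2.1) holds with $b(z)=z$. By convexity,
$$
\iint\varphi\,e\le\liminf_n\iint\varphi\,e_n
\tag{5.16}
$$
for every bounded $\varphi\ge0$ with compact support in $Q$.

For any spatial cut-off $\zeta$, the sequence $\partial_t(\zeta\mathbf m_n)$ is bounded in $L^1(0,T;H^{-3})$. Proposition 5.3 and the Aubin–Lions–Simon lemma give
$$
\zeta\mathbf m_n\to\zeta\mathbf m\quad\text{strongly in }L^2(0,T;H^{-1+\kappa/8}).
\tag{5.17}
$$
Pair this with the weak convergence of $\mathbf u_n$ in $L^2_tH^1_{x,\rm loc}$ and use (5.12). We obtain
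$$
\iint\varphi\,\varrho_n\mathbf u_n\otimes\mathbf u_n\to\iint\varphi\,\varrho\mathbf u\otimes\mathbf u
\tag{5.18}
$$
for $\varphi\in C^\infty_c(Q)$. The local $L^1$ bound extends this to all $\varphi\in C_c(Q)$.

By Corollary 5.6, $p(\varrho_n)\rightharpoonup\bar p$ in $L^1_{\rm loc}(Q)$. Hence (2.2) holds with pressure $\bar p$. It remains to show that $\bar p=p(\varrho)$.

#### 5.3.3 Density oscillations

With Lemma 5.5 available, we can follow the method of [9, 12]. Apply the lemma to the approximations with $\beta_n=\zeta T_k(\varrho_n)$. The corresponding $h_n$ are bounded in $L^2$, so the lemma also applies to the limit with $\beta=\zeta\overline{T_k(\varrho)}$.

By the Hölder bound, $\mathbf W_n\to\mathbf W$ uniformly. Therefore
$$
\mathbf Z_n=\partial_t\mathbf W_n+\operatorname{div}(\mathbf W_n\otimes\mathbf u_n)-\mathbf W_n\operatorname{div}\mathbf u_n
$$
converges to $\mathbf Z$ in distributions, and weakly in $L^2_tW^{1,q}_x$ by (5.13). In view of (5.17) and (5.18), the right-hand sides of (5.14) converge. Comparing the left-hand sides gives
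$$
\nu\Big(\overline{T_k(\varrho)\operatorname{div}\mathbf u}-\overline{T_k(\varrho)}\operatorname{div}\mathbf u\Big)=\overline{p(\varrho)T_k(\varrho)}-\bar p\;\overline{T_k(\varrho)}\ge0 .
\tag{5.19}
$$
The sign follows from the monotonicity of $p$ and $T_k$.

We have $|T_k(z)-T_k(y)|^{\gamma+1}\le(z^\gamma-y^\gamma)(T_k(z)-T_k(y))$. Also, $\bar p\ge p(\varrho)$ by convexity and $\overline{T_k(\varrho)}\le T_k(\varrho)$ by concavity. Thus, on each compact set $K$,
$$
\begin{aligned}
\limsup_n\int_K|T_k(\varrho_n)-T_k(\varrho)|^{\gamma+1}
&\le\int_K\Big(\overline{p(\varrho)T_k(\varrho)}-\bar p\;\overline{T_k(\varrho)}\Big)\\
&=\nu\lim_n\int_K\big(T_k(\varrho_n)-T_k(\varrho)\big)\operatorname{div}(\mathbf u_n-\mathbf u).
\end{aligned}
$$
Hölder's inequality now gives
$$
\sup_k\limsup_n\|T_k(\varrho_n)-T_k(\varrho)\|_{L^{\gamma+1}(K)}<\infty .
\tag{5.20}
$$

We use Feireisl's renormalization lemma [7, Lemma 3.8]. *Let $(\varrho_n,\mathbf u_n)$ satisfy (2.1) on a bounded open subset of $\mathbb R^4$. Suppose that $\varrho_n$ converges weakly in $L^1$, that $\mathbf u_n$ and $\nabla\mathbf u_n$ converge weakly in $L^2$, and that (5.20) holds on this set with an exponent greater than two. Then the limit satisfies (2.1) there.* Hence $(\varrho,\mathbf u)$ satisfies (2.1) in $\mathbb R^4$.

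Let $L_k(z)=z\int_1^zT_k(y)y^{-2}\,dy$, so that $zL_k'-L_k=T_k$. Up to a linear function, $L_k$ is a uniform limit of bounded functions $b$ allowed in (2.1), with $zb'-b$ also converging uniformly. We may therefore use $L_k$ in (2.1) and (5.15). Subtracting the equation for $L_k(\varrho)$ from the limit of the equations for $L_k(\varrho_n)$, and using (5.19), we get
$$
\partial_td_k+\operatorname{div}(d_k\mathbf u)\le\big(T_k(\varrho)-\overline{T_k(\varrho)}\big)\operatorname{div}\mathbf u,\qquad d_k=\overline{L_k(\varrho)}-L_k(\varrho).
$$

Now let $k\to\infty$. The difference $T_k(\varrho)-\overline{T_k(\varrho)}$ tends to zero in $L^1_{\rm loc}$ and is bounded in $L^{\gamma+1}_{\rm loc}$ by (5.20). It therefore tends to zero in $L^2_{\rm loc}$.

Since $0\le z\log z-L_k(z)\le1_{z>k}\,z\log z$, we have $d_k\to d$ in $L^1_{\rm loc}$. Put $\Lambda=\overline{\varrho\log^2\varrho}+\varrho\log^2\varrho$. The bound $|L_k(z)|\le z|\log z|$ and the Cauchy–Schwarz inequality give $|d_k|\le2\sqrt{\varrho\Lambda}$. Hence
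$$
|d_k|(1+|\mathbf u|)\le\varrho+\varrho|\mathbf u|^2+2\Lambda .
$$
By dominated convergence,
$$
\partial_td+\operatorname{div}(d\,\mathbf u)\le0\quad\text{in }\mathcal D'(\mathbb R^4).
\tag{5.21}
$$
The same bound, applied along a subsequence that realizes the lower limit, gives
$$
\int_0^T\!\!\int_Cd\,(1+|\mathbf u|)\le c(\gamma)\liminf_n\int_0^T\!\!\int_C(1+e_n).
\tag{5.22}
$$

#### 5.3.4 Vanishing of the defect

For a single outcome, (5.21) does not exclude oscillations arriving from infinity. Homogeneity excludes them.

By (5.22), (5.1) and Fatou's lemma, $d$ and $d\,\mathbf u$ are integrable in the mean on $(0,T)$. Test (5.21) with $\psi(t)\zeta(x)$, where both factors are non-negative and compactly supported, $\int\zeta=1$, $\psi'<0$ on $(0,T)$, and $\psi=0$ on $[T,\infty)$. Take expectations. The flux term vanishes by (2.3), and $d=0$ for $t<0$. Thus
$$
\int_0^T\psi'(t)\,\langle d(t)\rangle\,dt\ge0 .
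$$
Since $d\ge0$ and $T$ is arbitrary, $d=0$ almost surely.

The strict convexity of $z\log z$ now implies $\varrho_n\to\varrho$ in $L^1_{\rm loc}$, and hence $\bar p=p(\varrho)$. The limit is therefore almost surely a weak solution.

To obtain (2.4), multiply (5.1) by a non-negative test function of $\tau$ and integrate. Then use (5.16), the weak lower semicontinuity of the dissipation, and Fatou's lemma.

If $\mathcal V_0$ is rotation invariant, replace the solution by $(\varrho(t,\mathsf O^tx),\mathsf O\mathbf u(t,\mathsf O^tx))$, where $\mathsf O$ is an independent Haar distributed rotation, and rotate the data in the same way. This preserves homogeneity, the initial law and (2.4), and it makes the law rotation invariant.

Finally, weak solutions together with their data form a Borel set, since countably many conditions suffice in Definition 2.1. Its projection onto the data is analytic, hence $\mathcal V_0$-measurable. By the construction above, it has full measure. This completes the proof of Theorem 5.1. $\square$

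## 6 Concluding remarks

The estimates of Section 5.2 are deterministic and local, and they use no energy inequality. Probability supplies the local bounds, keeps mass in large balls, and removes the defect in (5.21). Theorem 5.1 is an almost sure statement: it does not give a global solution for every bounded non-decaying datum.

The condition $\gamma>3/2$ is used essentially in (5.11), and it includes the monatomic value $5/3$. We do not know whether the smaller exponents reached for finite total energy in [11, 13] are possible in the homogeneous setting.
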